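# Random Access to Grammar-Compressed Strings Needs Logarithmic Time in Linear Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A string of length $n$ generated by a grammar of size $g$ can be stored in $O(g)$ words so that any letter can be read in $O(\log n)$ time. The best known lower bound was $\Omega(\log n/\log\log n)$. We prove the tight bound $\Omega(\log n)$, even for binary strings and for randomized or nondeterministic data structures. More generally, we determine the whole time–space trade-off whenever $g\ge n^{\Omega(1)}$.

As a consequence, we strengthen the main theorem of De and Kempa. For RePair, Greedy, LongestMatch, every other global algorithm, Sequitur, Sequential, Bisection and LZD, the optimal access time in $O(\tau)$ times the compressor's output size is $\Theta(1+\log n/\log\tau)$, for every $\tau\ge2$.

## 1. Introduction

A *straight-line program* (SLP) is an acyclic context-free grammar with one rule per nonterminal. It generates one string, and its size is the total length of its right-hand sides. A *random access* query asks for the letter at a given position.

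Throughout, $n$ is the string length, $g$ the grammar size and $\sigma$ the alphabet size. A data structure has $M$ cells of $w$ bits. A *word* is a cell of $\Theta(\log n)$ bits. Logarithms are binary.

### 1.1 Previous results

**Upper bounds.** Bille et al. [BLR+15] achieve $O(\log n)$ time in $O(g)$ words; see also [GJL21]. Extending [BCPT15], Duyster and Kociumaka [DuK26] achieve, for every $\tau\ge2$,

$$O(\tau g)\ \text{words}\qquad\text{and}\qquad O\Big(\max\Big\{1,\ \log_\tau\frac{n\log\sigma}{g\log n}\Big\}\Big)\ \text{time}.\tag{1}$$

**Lower bounds.** All of the following are in the cell-probe model.

- Verbin and Yu [VY13] prove $\Omega(\log n/\log\log n)$ for $g\log^{O(1)}n$ words.
- De and Kempa [DeK24] prove the same bound for $|\mathrm{Alg}(T)|\log^{O(1)}n$ words. Here $\mathrm{Alg}(T)$ is the grammar produced on the input $T$ by any one of the compressors listed in Theorem 1.
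- Duyster and Kociumaka [DuK26] match (1), also for randomized and nondeterministic structures. They require $g\ge25w^{1+\varepsilon}\log n$ and $Mw\ge g\log n\cdot(w\log n)^{\varepsilon}$ for a constant $\varepsilon>0$.

None of these bounds exceeds $\Omega(\log n/\log\log n)$ in linear space. Duyster and Kociumaka call the possibility of $o(\log n)$ time in $O(g)$ space "the most important open problem" about grammar-compressed random access. The gap is also recorded in [BG26].

### 1.2 New results

All our lower bounds hold for deterministic, bounded-error randomized and nondeterministic cell-probe structures.

**Theorem 1.** *Let Alg be any global algorithm in the sense of [CLL+05] (such as RePair, Greedy or LongestMatch), or Sequitur, Sequential, Bisection or LZD. For infinitely many $n$ there are a number $g=n^{\Theta(1)}$ and a family of length-$n$ strings $W$ with $|\mathrm{Alg}(W)|\le g$ such that the following holds. For every $\tau\ge2$, random access to this family in $O(\tau g)$ words requires*

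$$\Omega(\log n/\log\tau)$$

*probes. In particular, no data structure of $O(|\mathrm{Alg}(W)|)$ words answers queries in $o(\log n)$ time.*

The main theorem of [DeK24] is the case $\tau=\log^{\Theta(1)}n$. Theorem 1 gives an asymptotically larger bound for all $\tau=\log^{o(1)}n$. By (1), it is tight for all $2\le\tau\le n$.

The logarithmic bound is new even when the grammar is not tied to a compressor. In that setting we obtain a bound in terms of all parameters. Call an SLP *dyadic* if every rule has the form $X\to YZ$, where $Y$ and $Z$ have expansions of equal length.

**Theorem 2.** *For every $\varepsilon>0$ there are $c,R_0>0$ with the following property. Let $2\le\sigma\le n$ and $g\ge\max\{2,\log^{2+\varepsilon}n\}$, and suppose that*

$$R:=\frac{n\log\sigma}{g\log g}\ge R_0 .$$

*Consider the length-$n$ strings over $\sigma$ letters that have an SLP of size at most $g$. Every random access structure for them with $M$ cells of $w$ bits and $t$ probes satisfies*

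$$t\ \ge\ c\cdot\min\left\{\frac{g\log g}{w},\ \frac{\log R}{\log\big(2+\frac{Mw}{g\log g}\big)}\right\}.$$

*If $n$ is a power of two, this holds already for dyadic SLPs.*

There is no assumption on $M$ or $w$. For $w\ge\log n$, Theorem 2 contains the lower bound of [DuK26].

**Corollary 3.** *Fix $\varepsilon>0$. Let $n^\varepsilon\le g\le n$, $2\le\sigma\le n$ and $R\ge2$. For every $\tau\ge2$, the optimal query time in $O(\tau g)$ words is $\Theta(1+\log R/\log\tau)$. In particular, for $n^\varepsilon\le g\le n^{1-\varepsilon}$, the optimal query time in $O(g)$ words is $\Theta(\log n)$, already for binary strings.*

Finally, let $\delta(W)=\max_\ell d_\ell(W)/\ell$, where $d_\ell(W)$ is the number of distinct length-$\ell$ substrings of $W$. Block trees give access in $O(\log(n/\delta))$ time using $O(\delta\log(n/\delta))$ words [KNP23]. This time is also optimal in the worst case.

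**Theorem 4.** *No data structure stores every binary string $W$ of length $n$ in $O(\delta(W)\log n)$ words and supports random access in $o(\log n)$ probes.*

**Limitations.** As in [DeK24], the strings of Theorem 1 use an alphabet of polynomial size, except for Bisection, where they are binary. For $\log^{2+\varepsilon}n\le g\le n^{o(1)}$ and $O(g)$ words, Theorem 2 gives $\Omega(\log n/\log(\log n/\log g))$. This is tight for dyadic SLPs (Section 6.2). We do not know whether it is tight for general SLPs.

### 1.3 The idea

The hard string records the outcomes of all walks of length $L$ on an expander with $m$ vertices. Before each step, the walk passes through an unknown permutation of the vertices. The string has a grammar of size $O(mL)$, and the permutations carry $\Theta(mL\log m)$ bits.

We use cell sampling [PTW10, Lar12]. If queries make $o(L)$ probes, then a small constant fraction of the memory answers a $2^{-o(L)}$ fraction of the queries. The main step, Lemma 6, shows that even so few answers reveal $\Omega(mL\log m)$ bits about the permutations. This is more than the sampled cells can hold.

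To prove the lemma, we go forward through the layers and hide the permutation entries that are least useful for the answered queries. Expansion guarantees that we can hide $\Omega(m)$ entries in most layers. We then go backward and narrow each hidden entry down to a short list of candidates.

## 2. Model and tools

Write $[m]=\{0,\dots,m-1\}$. Positions in strings start at $0$. The *height* of a symbol in a dyadic SLP is the logarithm of its expansion length. Distinct nonterminals may have the same expansion.

A data structure for an indexed family $(T_\pi)$ of equal-length strings assigns $M$ cells of $w$ bits to each index $\pi$. The query algorithm knows the family but not $\pi$.

- In the **randomized** model, the memory and the query algorithm may depend on shared random coins. A query $q$ makes at most $t$ adaptive probes. For each $\pi$ and $q$, it returns $T_\pi[q]$ with probability at least $2/3$. This includes deterministic structures.
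- In the **nondeterministic** model [WY14], each pair $(\pi,q)$ has a certificate of at most $t$ cells. Every $\pi'$ whose memory agrees with that of $\pi$ on these cells satisfies $T_{\pi'}[q]=T_\pi[q]$.

A family $(W_\pi)$ of equal-length strings *encodes* $(T_\pi)$ if, for each $q$, there are a position $q'$ and a function $f_q$, both independent of $\pi$, such that $T_\pi[q]=f_q(W_\pi[q'])$. In either model, a structure for $(W_\pi)$ then gives one for $(T_\pi)$ with the same $M,w,t$.

We use one standard fact about expanders. Let $J$ be the $m\times m$ matrix with all entries $1/m$, and let $\|\cdot\|$ be the spectral norm.

**Fact.** *Let $D=8^{12}$. For every perfect square $m$ there are permutations $\gamma_0,\dots,\gamma_{D-1}$ of $[m]$ such that the average $A$ of their permutation matrices satisfies $\|A-J\|\le1/4$.*

Indeed, the normalized adjacency matrix $A_0$ of the Margulis–Gabber–Galil graph is an average of eight permutation matrices, and $\|A_0-J\|\le5\sqrt2/8$ [HLW06, Theorem 8.2]. Take $A=A_0^{12}$.

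## 3. The hard strings

In Sections 3–5, fix $\beta\in(0,1/5]$. Hidden constants may depend on $\beta$. Let $m$ be a power of four that is sufficiently large in terms of $\beta$, and let $L$ be an integer with

$$50\le L\le m^{1-3\beta}.$$

Put

$$k=\lfloor m^{1-\beta}\rfloor,\qquad\theta=2^{-L},\qquad\rho=2^{-L/5},\qquad B=\frac{\beta}{4000}\,mL\log m .$$

### 3.1 A code with a small grammar

**Lemma 5.** *There are a power of two $K\le2^{O(L)}\log m$ and strings $C_z\in\{-1,1\}^K$, for $z\in[m]$, with the following properties.*

*(a) For every $Z\subseteq[m]$ with $|Z|=k$,*

$$\Pr_{j\in[K]}\Big[\Big|\frac1k\sum_{z\in Z}C_z[j]\Big|>\frac14\Big]\le\theta .$$

*(b) All the $C_z$ are expansions of nonterminals in one dyadic system of rules. It has $O(mL)$ nonterminals, at most $2m$ of each height.*

*Proof.* Given $Z$, write $F(j)=\frac1k\sum_{z\in Z}C_z[j]$.

**Case 1: $L\le\frac18\log m$.** Let $\alpha=2^{-L-5}$, and let $K$ be the least power of two that is at least $2\alpha^{-2}\log m$. Then $K\le2^{2L+12}\log m\le\sqrt m$.

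Choose $\sqrt m$ independent uniform strings in $\{-1,1\}^K$. By Hoeffding's inequality, a given pair has inner product larger than $\alpha K$ in absolute value with probability at most $2e^{-K\alpha^2/2}\le2/m$. There are fewer than $m/2$ pairs, so some choice has no such pair. Use each string of this choice as $C_z$ for exactly $\sqrt m$ indices $z$.

Since $k\ge m^{3/4}$ and $m^{-1/4}\le\alpha$,

$$\mathbb E F^2\le\frac{\sqrt m}{k}+\alpha\le2\alpha .$$

Markov's inequality gives $\Pr[|F|>1/4]\le32\alpha=\theta$. For (b), take one complete binary tree for each of the $\sqrt m$ strings. This uses at most $K\sqrt m\le m$ nonterminals.

**Case 2: $L>\frac18\log m$.** Let $r=2\lceil L/(\beta\log m)\rceil$ and $K=m^r$. Then $r\log m\le(2/\beta+16)L$. Also $r\le2L$, so $16r/k\le64m^{-2\beta}\le m^{-\beta}$.

We use the standard polynomial construction of $r$-wise independent signs. Identify $[m]$ with the field $\mathbb F_m$, and fix a nonzero $\mathbb F_2$-linear map $\lambda:\mathbb F_m\to\mathbb F_2$. Read the $r\log m$ bits of $j\in[K]$ as the coefficients, in a fixed $\mathbb F_2$-basis, of a polynomial $P_j$ over $\mathbb F_m$ of degree less than $r$. Set

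$$C_z[j]=(-1)^{\lambda(P_j(z))}.$$

For uniform $j$, these $m$ signs are uniform and $r$-wise independent. Hence $k^r\,\mathbb EF^r$ is the number of tuples in $Z^r$ in which every value occurs an even number of times. This number is at most $(r-1)!!\,k^{r/2}\le(rk)^{r/2}$. Since $r$ is even,

$$\Pr[|F|>1/4]\le(16r/k)^{r/2}\le m^{-\beta r/2}\le\theta .$$

For fixed $z$, the exponent $\lambda(P_j(z))$ is linear in the bits of $j$. So all aligned blocks of $C_z$ of a given power-of-two length are equal up to sign. Two nonterminals per height therefore suffice for each $z$. The total is at most $2mr\log m=O(mL)$. ∎

### 3.2 The family

Let $\pi=(\pi_1,\dots,\pi_L)$ range over all $L$-tuples of permutations of $[m]$. Set $X_{L+1,u}=C_u$. For $i=L,\dots,1$, define

$$Y_{i,z}=X_{i+1,\gamma_0(z)}\cdots X_{i+1,\gamma_{D-1}(z)},\qquad X_{i,u}=Y_{i,\pi_i(u)} .$$

The hard string is

$$T_\pi=X_{1,0}X_{1,1}\cdots X_{1,m-1}.$$

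Its positions are the tuples $q=(u_1,a_1,\dots,a_L,j)$ in $Q=[m]\times[D]^L\times[K]$, in lexicographic order. Each position defines a *walk* $u_1,\dots,u_{L+1}$, and

$$u_{i+1}=\gamma_{a_i}(\pi_i(u_i)),\qquad T_\pi[q]=C_{u_{L+1}}[j].$$

For every $\pi$ and uniform $q$, each $u_i$ is uniform on $[m]$.

The strings $Y_{i,z}$ depend only on $\pi_{i+1},\dots,\pi_L$. Their positions are the tuples $y=(a_i,\dots,a_L,j)$. For fixed $a_i,\dots,a_L$ there is a permutation $\psi$ of $[m]$ such that $Y_{i,z}[y]=C_{\psi(z)}[j]$ for all $z$ and $j$. Apply Lemma 5(a) to $\psi(Z)$ and average over $a_i,\dots,a_L$. This gives

$$\Pr_y\Big[\Big|\frac1k\sum_{z\in Z}Y_{i,z}[y]\Big|>\frac14\Big]\le\theta\qquad\text{whenever }|Z|=k.\tag{2}$$

The definition yields a dyadic SLP $G_\pi$ for $T_\pi$, made of three parts:

- the nonterminals of Lemma 5(b) that are reachable from the strings $C_z$;
- a complete binary tree of $D-1$ new nonterminals for each $Y_{i,z}$, whose root also represents $X_{i,\pi_i^{-1}(z)}$;
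- a complete binary tree of $m-1$ new nonterminals on top.

Since the maps $\pi_i$ and $\gamma_0$ are onto, every nonterminal is reachable from the start symbol. The number of nonterminals of each height is independent of $\pi$ and is at most $Dm$. For a constant $\kappa=\kappa(\beta)\ge1$,

$$|G_\pi|\le\kappa mL,\qquad m<|T_\pi|\le2^{\kappa L}m\log m.\tag{3}$$

## 4. Few answers reveal much of the input

A *partial guess* is a function $\varphi:Q\to\{-1,0,1\}$, where $0$ means "no answer". Its *score* on $\pi$ is

$$\operatorname{sc}(\varphi,\pi)=\mathbb E_{q\in Q}\Big[\varphi(q)T_\pi[q]-\tfrac14|\varphi(q)|\Big].$$

**Lemma 6.** *For every partial guess $\varphi$, at most a $2^{-2B}$ fraction of all $\pi$ satisfy $\operatorname{sc}(\varphi,\pi)\ge\rho$.*

*Proof.* Fix $\varphi$, and call $\pi$ *good* if $\operatorname{sc}(\varphi,\pi)\ge\rho$. Let $h=m/256$.

**Step 1: choosing the entries to hide.** Fix a good $\pi$. For $i=1,\dots,L$ in turn, we define disjoint sets $U_i,H_i\subseteq[m]$ of *kept* and *hidden* vertices.

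Call a position *alive at $i$* if its walk satisfies $u_1\in U_1,\dots,u_{i-1}\in U_{i-1}$. For $1\le i\le L+1$, define

$$\mu_i(u)=\mathbb E_q\Big[\mathbf 1[q\text{ is alive at }i\text{ and }u_i=u]\cdot\big(\varphi(q)T_\pi[q]-\tfrac14|\varphi(q)|\big)\Big],$$

and let $\Phi_i=\sum_u\mu_i(u)$. Thus $\Phi_1\ge\rho$ and $\Phi_{i+1}=\sum_{u\in U_i}\mu_i(u)$.

Let $E_i=\{u:\mu_i(u)>\theta/m\}$.

- If $|E_i|<m/16$, call layer $i$ *narrow* and put $H_i=\emptyset$.
- Otherwise call it *wide*. Let $H_i$ consist of the $h$ elements of $E_i$ with the smallest values of $\mu_i$, breaking ties by index.

In both cases put $U_i=E_i\setminus H_i$.

The vertices outside $E_i$ contribute at most $\theta$ to $\Phi_i$. The weights in $E_i$ are positive, and $H_i$ carries at most $1/16$ of their sum. Therefore

$$\Phi_{i+1}\ge\tfrac{15}{16}(\Phi_i-\theta).$$

Using $15/16\ge2^{-1/10}$ and $L\ge50$, we obtain

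$$\Phi_{L+1}\ \ge\ (15/16)^L\rho-15\theta\ \ge\ 2^{-3L/10}-15\cdot2^{-L}\ >\ 2^{-L/2}.\tag{4}$$

**Step 2: more than half of the layers are wide.** This is the usual hitting argument for expander walks [AKS87, HLW06]. Let $P_i$ be the permutation matrix of $\pi_i$, and let $\Pi_i$ be the coordinate projection onto $U_i$. Each position contributes at most $1$ inside the expectation defining the score, so

$$\Phi_{L+1}\le\Pr_q[q\text{ is alive at }L+1]=\frac1m\mathbf 1^{\mathsf T}(AP_L\Pi_L)\cdots(AP_1\Pi_1)\mathbf 1\le\prod_{i=1}^L\|AP_i\Pi_i\| .$$

Every factor is at most $1$. For a narrow layer, $JP_i=J$ gives

$$\|AP_i\Pi_i\|\le\|J\Pi_i\|+\|A-J\|\le\sqrt{|U_i|/m}+\tfrac14\le\tfrac12 .$$

By (4), fewer than $L/2$ layers are narrow.

**Step 3: each hidden entry has few possible values.** Call $(U_i,H_i)_{i=1}^L$ the *pattern* of $\pi$. Consider all good $\pi$ that share a given pattern and given restrictions $\pi_i|_{[m]\setminus H_i}$ for all $i$. We count them by choosing the missing values in the order $i=L,L-1,\dots,1$.

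Suppose that $\pi_{i+1},\dots,\pi_L$ have been completed, and let $u\in H_i$. We claim that fewer than $k$ values of $\pi_i(u)$ are possible.

Split a position as $q=(x,y)$, with $x=(u_1,a_1,\dots,a_{i-1})$ and $y=(a_i,\dots,a_L,j)$. Let $\mathcal P$ be the set of prefixes $x$ whose walk satisfies

$$u_1\in U_1,\ \dots,\ u_{i-1}\in U_{i-1},\quad u_i=u .$$

Before reaching layer $i$, these walks use no hidden entry. Hence $\mathcal P$ is determined by the pattern and the given restrictions. Since $u_i$ is uniform, $\Pr_x[x\in\mathcal P]\le1/m$.

The strings $Y_{i,z}$ are determined by $\pi_{i+1},\dots,\pi_L$. So the data fixed so far determine, for every $z\in[m]$, the number

$$\nu(z)=\mathbb E_{x,y}\Big[\mathbf 1[x\in\mathcal P]\cdot\big(\varphi(x,y)Y_{i,z}[y]-\tfrac14|\varphi(x,y)|\big)\Big].$$

Every $\pi$ under consideration satisfies $\nu(\pi_i(u))=\mu_i(u)>\theta/m$, because $H_i\subseteq E_i$.

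Suppose that $\nu(z)>\theta/m$ for all $z$ in some set $Z$ of size $k$. Put $F(y)=\frac1k\sum_{z\in Z}Y_{i,z}[y]$. For all $x$ and $y$,

$$\varphi(x,y)F(y)-\tfrac14|\varphi(x,y)|\le\mathbf 1\big[|F(y)|>\tfrac14\big].$$

As $x$ and $y$ are independent, (2) gives

$$\frac\theta m<\frac1k\sum_{z\in Z}\nu(z)\le\Pr_x[x\in\mathcal P]\cdot\Pr_y\big[|F(y)|>\tfrac14\big]\le\frac\theta m .$$

This contradiction proves the claim.

**Step 4: counting.** There are at most $3^{mL}$ patterns. For a fixed pattern, the restriction of $\pi_i$ can be chosen in $m!$ ways in a narrow layer and in $m!/h!$ ways in a wide layer. By Step 3, each wide layer then has at most $k^h$ completions. For large $m$,

$$\frac{k^h}{h!}\le\Big(\frac{ek}{h}\Big)^h\le(256e\,m^{-\beta})^h\le m^{-\beta h/2}.$$

There are $(m!)^L$ tuples in all, and every good tuple has more than $L/2$ wide layers. So the fraction of good tuples is at most

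$$3^{mL}\,m^{-\beta hL/4}=3^{mL}\,m^{-\beta mL/1024}\le m^{-\beta mL/2000}=2^{-2B}.\qquad∎$$

## 5. The cell-probe bound

**Proposition 7.** *Every randomized or nondeterministic structure for $(T_\pi)$ with $M$ cells of $w$ bits and $t$ probes satisfies*

$$t\ \ge\ \min\left\{\frac B{2w},\ \frac{L}{10\log(2+4Mw/B)}\right\}.$$

*Proof.* Let $s=\lfloor B/w\rfloor$. If $2t>s$, then $2t\ge s+1>B/w$ and we are done. So assume $2t\le s$. Add dummy cells if needed, so that the memory has $M'=\max\{M,s\}$ cells.

Choose a uniformly random set $S$ of $s$ addresses. A fixed set of $t$ addresses is contained in $S$ with probability

$$p=\prod_{i=0}^{t-1}\frac{s-i}{M'-i}.$$

We turn the cells in $S$ into a partial guess $\varphi$.

*Randomized model.* We may assume that every run probes exactly $t$ distinct cells and returns $\pm1$. Let $\varphi(q)$ be the output on query $q$ if all its probes lie in $S$, and $0$ otherwise. The guess $\varphi$ is determined by the coins, the set $S$ and the contents of $S$: simulate each query until it finishes or probes outside $S$.

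For fixed $\pi$, $q$ and coins, $\varphi(q)\ne0$ with probability exactly $p$. Averaging also over the coins gives $\mathbb E|\varphi(q)|=p$ and $\mathbb E[\varphi(q)T_\pi[q]]\ge p/3$. So the expected score is at least $p/3-p/4=p/12$.

*Nondeterministic model.* Consider all inputs whose memory agrees with the given memory on $S$. If they have a common letter at $q$, let $\varphi(q)$ be that letter. Otherwise let $\varphi(q)=0$. This guess is determined by $S$ and its contents, and it is never wrong. It answers $q$ whenever $S$ contains a certificate for $q$. So the expected score is at least $3p/4\ge p/12$.

In both models, average over a uniform $\pi$. We can then fix $S$ and the coins so that

$$\mathbb E_\pi\operatorname{sc}(\varphi_\pi,\pi)\ge p/12,$$

where $\varphi_\pi$ is the guess obtained from the memory of $\pi$. It depends only on the contents of $S$, so there are at most $2^{sw}\le2^B$ distinct guesses $\varphi_\pi$.

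Suppose that $p\ge24\rho$. Scores are at most $1$, so at least a $\rho$ fraction of all $\pi$ satisfy $\operatorname{sc}(\varphi_\pi,\pi)\ge\rho$. Lemma 6 and a union bound give $\rho\le2^B\cdot2^{-2B}=2^{-B}$. This is false, because $B>L/5$.

Hence $p<24\rho\le2^{-L/10}$. In particular $t\ge1$, so $s\ge2$ and $s\ge B/(2w)$. Since $t\le s/2$,

$$2^{-L/10}>p\ge\Big(\frac{s}{2M'}\Big)^t\ge\Big(2+\frac{4Mw}B\Big)^{-t}.$$

Taking logarithms finishes the proof. ∎

## 6. Proofs of the theorems

### 6.1 Specific compressors

We use the grammar boosting lemmas of De and Kempa, with the compressors as defined in their paper. What matters here is that these lemmas lose only a constant factor in size.

**Boosting lemmas** ([DeK24], Sections 5.1–5.4 of the arXiv version). *Let $G$ be an SLP in which every right-hand side has length two and every nonterminal is reachable. List its nonterminals $V_1,\dots,V_v$ by nondecreasing expansion length, with rules $V_i\to V_i'V_i''$. Let $\mathtt a_i,\mathtt b_i$ be distinct new letters. Put $e(x)=f(x)=x$ for terminals $x$, and*

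$$e(V_i)=e(V_i')\,\mathtt a_i\,e(V_i''),\qquad f(V_i)=f(V_i')\,\mathtt a_{2i-1}\,f(V_i'')\,\mathtt a_{2i}.$$

*With products denoting concatenation, the following hold.*

1. *On $\prod_{i=1}^v e(V_i)\,\mathtt b_{2i-1}\,e(V_i)\,\mathtt b_{2i}$, every global algorithm, Sequential and Sequitur output a grammar of size $\frac72|G|$.*
2. *On $\prod_{i=1}^v f(V_i)f(V_i)$, LZD outputs a grammar of size $\frac92|G|$.*

**Proof of Theorem 1.** Take $\beta=1/5$ and $L=\log m$, where $m$ is any sufficiently large power of four. By (3), $|G_\pi|\le\kappa m\log m$ and $|T_\pi|=m^{\Theta(1)}$. Also $B=\Theta(m\log^2m)$.

For Bisection, let $W_\pi=T_\pi$. On a string whose length is a power of two, Bisection creates one binary rule for each distinct aligned block of power-of-two length at least two. Each such block is the expansion of a nonterminal of $G_\pi$. So the output has size at most $|G_\pi|$.

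For the other algorithms, let $W_\pi$ be the appropriate boosted string of $G_\pi$. We check that $(W_\pi)$ encodes $(T_\pi)$.

- The lengths of $e(V_i)$ and $f(V_i)$ depend only on the height of $V_i$. The number of nonterminals of each height is independent of $\pi$. So all $W_\pi$ have the same length $n$, and $|T_\pi|\le n\le6|G_\pi|\,|T_\pi|$.
- The start symbol is $V_v$, so the last copy of $e(V_v)$ or $f(V_v)$ begins at a position independent of $\pi$.
- That copy is $T_\pi$ with new letters inserted. The places of insertion depend only on the shape of the parse tree, which is the same complete binary tree for all $\pi$.

In every case, $n=m^{\Theta(1)}$ and $|\mathrm{Alg}(W_\pi)|\le g:=\frac92\kappa m\log m$. A structure with $O(\tau g)$ words has $Mw/B=O(\tau)$ and $B/w=\Omega(m\log m)$. Proposition 7 gives $t=\Omega(L/\log\tau)=\Omega(\log n/\log\tau)$. ∎

### 6.2 General grammars

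**Proof of Theorem 2.** We may assume $\varepsilon\le1$. Put $\beta=\varepsilon/10$, and let $\kappa$ be as in (3). The hypotheses give $R\le n$. So a large $R_0$ makes $R$, $n$ and $g$ as large as we need.

Let $L=\lfloor(\log R)/(2\kappa)\rfloor\ge50$, and let $m$ be the largest power of four with $2\kappa mL\le g$. Since $L\le\log n\le g^{1/(2+\varepsilon)}$,

$$m>\frac g{8\kappa L}\ge\frac{g^{(1+\varepsilon)/(2+\varepsilon)}}{8\kappa}\ge\sqrt g .$$

Moreover $L\le(8\kappa m)^{1/(1+\varepsilon)}\le m^{1-3\beta}$, because $1/(1+\varepsilon)\le1-5\beta$. Thus Section 3 applies, with $|G_\pi|\le g/2$ and $B=\Theta(g\log g)$.

Let $b$ be the largest power of two with $b\le\log\sigma$. Then $b\le\log n\le m<|T_\pi|$. Replace each aligned block of $b$ signs in $T_\pi$ by one letter of an alphabet of size $2^b\le\sigma$. A dyadic SLP for the new string is obtained from $G_\pi$ by turning the symbols of height $\log b$ into terminals. By (3), the new length is at most

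$$\frac{2\sqrt R\,m\log m}{\log\sigma}\le\frac{2\sqrt R\,g\log g}{\log\sigma}=\frac{2n}{\sqrt R}\le n .$$

Append copies of a fixed letter to reach length exactly $n$. This adds $O(\log n)\le g/2$ to the grammar size. If $n$ is a power of two, we pad by repeatedly doubling the length, which keeps the grammar dyadic.

The resulting family encodes $(T_\pi)$ and has SLPs of size at most $g$. Apply Proposition 7 with $L=\Theta(\log R)$ and $B=\Theta(g\log g)$. ∎

**Proof of Corollary 3.** Here $\log g=\Theta(\log n)$, so the upper bound is (1). If $R$ is bounded, the lower bound only says that one probe is needed. Otherwise apply Theorem 2, noting that $g\log g/w=\Omega(g)=\Omega(\log R)$ and $Mw/(g\log g)=O(\tau)$. ∎

**Tightness for dyadic SLPs.** The dyadic case is singled out in [DuK26] as a variant of the open problem. Suppose that $\sigma\le g$ and $w\ge\log g$. Then both terms of Theorem 2 are attained for dyadic SLPs, up to constant factors and an additive constant.

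For the first term, store the grammar in $O(g\log g)$ bits and read all of it. For the second, let $\tau\ge2$ be a power of two, and store:

- the descendants of the start symbol at depth $\lfloor\log g\rfloor$;
- for each nonterminal, its descendants $\log\tau$ levels below, stopping at terminals;
- the expansions that have at most $\log g/\log\sigma$ letters.

This takes $O(\tau g\log g)$ bits. The bits of the query position say which pointers to follow, so a query makes $O(1+\log R/\log\tau)$ probes.

### 6.3 Substring complexity

**Proof of Theorem 4.** Again take $\beta=1/5$ and $L=\log m$. Let $I_h$ be the string of $4^h$ copies of the letter $+1$. Put $\operatorname{pad}(x)=x$ for terminals $x$. For a rule $X\to YZ$ of $G_\pi$ with $X$ of height $h+1$, put

$$\operatorname{pad}(X)=\operatorname{pad}(Y)\,I_h\,\operatorname{pad}(Z)\,I_h .$$

A symbol of height $h$ has padded length $4^h$. Let $W_\pi$ be the padded string of the start symbol. It is binary and has length $n=|T_\pi|^2=m^{\Theta(1)}$. The padding is inserted at places independent of $\pi$, so $(W_\pi)$ encodes $(T_\pi)$.

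Let $1\le\ell\le n$, and choose $h\ge0$ with $4^{h-1}<\ell\le4^h$. Cut $W_\pi$ into aligned blocks of length $4^h$. Each block is $I_h$ or $\operatorname{pad}(X)$ for a symbol $X$ of height $h$. Of any two consecutive blocks, at least one is $I_h$.

Hence every length-$\ell$ substring occurs in $I_h\operatorname{pad}(X)I_h$ for one of at most $Dm$ symbols $X$. It follows that

$$d_\ell(W_\pi)\le3\cdot4^hDm\le12Dm\ell,$$

and so $\delta(W_\pi)=O(m)$.

A structure of $O(\delta\log n)$ words therefore has $Mw=O(m\log^2m)=O(B)$ on this family. Proposition 7 gives $t=\Omega(L)=\Omega(\log n)$. ∎
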